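\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mfs}{\mathfrak{S}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\dR}{\mathrm{dR}}
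\newcommand{\reg}{\mathrm{reg}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\dia}{\diamond}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{Im}

\title[Borcherds products and the Shimura class]
{Borcherds products at supersingular points and the Shimura class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a characteristic $p$ counterpart of Borcherds' theorem on the regularized theta lift, for every even lattice of signature $(n,2)$ and every prime $p\geq5$ not dividing its discriminant. The Shimura class of $X_0(p)$ takes the place of integration over the modular curve. At a superspecial point, the norm of a Borcherds product is the inverse of the Shimura class of the input form paired with the theta series of special endomorphisms. At a general supersingular point there is one more factor, a finite product of crystalline periods. Both formulas hold after inverting $6$. They extend to all dimensions, and to inputs with poles, the theta identity behind Zhang's compatibility theorem for the Stark and Harris--Venkatesh conjectures.
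\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The unramified part of the covering $X_1(p)\to X_0(p)$ defines the \emph{Shimura class} $\mfs_p$, a homomorphism from integral cusp forms of weight $2$ and level $p$ to $\F_p^\times\otimes\Z[1/6]$. For a newform $f$ of weight $1$, Harris and Venkatesh \cite{hv} conjecture that the value of $\mfs_p$ on the trace of $f(\tau)f^*(p\tau)$ is the reduction of a global unit. Zhang \cite{zhang} conjectures that the logarithm of the same unit is the Petersson norm of $f$, and treats the imaginary dihedral case. His argument compares two identities for the theta kernel of a quaternion algebra. One computes its integral over the modular curve. The other, due to Darmon--Harris--Rotger--Venkatesh \cite{dhrv}, computes its Shimura class. Both answers are logarithms of $\Delta(z_1)\Delta(z_2)$.

This suggests that $\mfs_p$ is the analogue at $p$ of integration over the modular curve. The most general setting in which that integral is known to produce logarithms of algebraic functions is the theta lift of Borcherds \cite{borcherds}. We show that the analogy holds for the whole Borcherds lift, in every dimension and with the same normalization at $\infty$ and at $p$.

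Let $(L,Q)$ be an even lattice of signature $(n,2)$ with $n\geq1$, bilinear form $[u,v]=Q(u+v)-Q(u)-Q(v)$, and discriminant group $D=L^\vee/L$. Let $M^!_L$ be the group of weakly holomorphic forms
\[
 g=(g_\mu)_{\mu\in D},\qquad g_\mu=\sum_m c(m,\mu)q^m,\qquad c(m,\mu)\in\Z,
\]
of weight $1-n/2$ for the dual of the Weil representation of $L$. The $\GSpin$ Shimura variety of $L$ has a smooth model $\cM$ over $\Z_{(p)}$ for each prime $p\nmid 6|D|$. It carries a tautological line bundle $\omega$ and special divisors $\cZ(m,\mu)$. Put $\cZ(g)=\sum_{m>0,\,\mu}c(-m,\mu)\cZ(m,\mu)$.

A geometric point $x$ of $\cM$ has a positive definite lattice $L(x)$ of special endomorphisms, and sets $L_\mu(x)\subset L(x)\otimes\Q$ with $L_0(x)=L(x)$. For $v\in L_\mu(x)$ write $c(v)=c(-Q(v),\mu)$. Each nonzero $v$ gives a branch of a special divisor through $x$, and deformation theory gives this branch a normalized local equation $f_v$, which is a section of $\omega^{-1}$ (Section \ref{sec:special}). If $\psi$ is a rational section of $\omega^{c(0,0)}$ with divisor $\cZ(g)$, its \emph{leading term} at $x$ is the nonzero vector
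\begin{equation}\label{eq:leading}
 \psi^*(x)=\Big(\psi\prod_{v\neq0}f_v^{-c(v)}\Big)(x)\in\omega_x^{\kappa(x)},
 \qquad \kappa(x)=\sum_\mu\sum_{v\in L_\mu(x)}c(v).
\end{equation}
Away from the special divisors occurring in $\cZ(g)$, this is just $\psi(x)$.

At a complex point $z$, let $\theta_z$ be the Siegel theta function of $L$ and give $\omega_z\subset L\otimes\C$ the norm $\|\xi\|^2=-[\xi,\bar\xi]/(4\pi e^{\gamma})$, where $\gamma$ is Euler's constant. At a supersingular point $x$ over $\F=\overline{\F}_p$, the lattice $L(x)$ has rank $n+2$, and we put
\[
 \theta_{x,\mu}=\sum_{v\in L_\mu(x)}q^{Q(v)}.
\]
Then $g\cdot\theta_x=\sum_\mu g_\mu\theta_{x,\mu}$ is a weakly holomorphic form of weight $2$ on $\Gamma_0(p)$. We extend $\mfs_p$ to such forms in Section \ref{sec:shimura}. The $p$-part $\Omega_x$ of $L(x)^\vee/L(x)$ is an $\F_p$-vector space of dimension $2\sigma\geq2$, and $x$ is \emph{superspecial} if $\sigma=1$. In that case $\omega_x$ has a natural norm $\|\cdot\|^2:\omega_x\to\F$, homogeneous of degree $p+1$. It is determined by $\|u_\dR\|^2=Q(u)/p$, where $u_\dR$ is the de Rham realization of $u\in L(x)\cap pL(x)^\vee$.

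\begin{theorem}\label{thm:main}
Let $g\in24M^!_L$. There is a rational section $\psi$ of $\omega^{c(0,0)}$, defined over $\Q$ and with divisor $\cZ(g)$ on $\cM$ for every $p\nmid6|D|$, such that:
\begin{enumerate}[(a)]
\item at every complex point $z$,
\[
 \|\psi^*(z)\|^{-2}=\exp\int^{\reg}_{\SL_2(\Z)\backslash\mathbb H}g\cdot\theta_z\,d\mu;
\]
\item for every prime $p\nmid6|D|$ and every superspecial point $x\in\cM(\F)$,
\[
 \|\psi^*(x)\|^{-2}=\mfs_p(g\cdot\theta_x)\qquad\text{in }\F^\times\otimes\Z[1/6].
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Here $d\mu$ is the hyperbolic measure. The section $\psi$ is the Borcherds product of $g$. Part (a) is Borcherds' theorem, and rationality and the divisor on $\cM$ are due to Howard--Madapusi Pera \cite{hm}, for $g$ divisible by an integer depending on $L$. When $\cM(\C)$ is connected, these properties determine $\psi$ up to sign. The new assertion is (b).
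\end{remark}

\begin{remark}
Take $L=M_2(\Z)$ and $g$ constant, so that $\psi$ is a power of $\Delta(z_1)\Delta(z_2)$. Then (a) is the pointwise form of Zhang's identity $\Theta^*(1)=1\otimes\mathcal E_0+\mathcal E_0\otimes1$, and (b) corresponds to the identity of \cite[Theorem 5.4]{dhrv}. The latter belongs to the theory of higher Eisenstein elements of Merel \cite{merel} and Lecouturier \cite{lecouturier}. Our proof uses neither Hecke operators nor the Eisenstein ideal.
\end{remark}

Part (b) is the case $\sigma=1$ of a formula on the entire supersingular locus. The form $\sq=pQ\bmod p$ makes $\Omega_x$ a quadratic space over $\F_p$. Let $\pair{\,,}$ be its bilinear form and $\Phi$ the Frobenius of $\Omega_x\otimes\F$. Following Ogus \cite{ogus}, the crystal at $x$ is described by a \emph{period vector} $e\in\Omega_x\otimes\F$, unique up to scaling, and $e$ determines a basis $\xi_e$ of $\omega_x$ (Section \ref{sec:ss}). For $v\in L(x)^\vee$ with class $(\mu,\bar v)$ in $L(x)^\vee/L(x)=D\oplus\Omega_x$, write again $c(v)=c(-Q(v),\mu)$.

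\begin{theorem}\label{thm:product}
Let $g$ and $\psi$ be as in Theorem \ref{thm:main}, let $p\nmid6|D|$, and let $x\in\cM(\F)$ be any supersingular point. In $\F^\times\otimes\Z[1/6]$,
\[
 \left(\frac{\psi^*(x)}{\xi_e^{\kappa(x)}}\right)^{p+1}\pair{e,\Phi^\sigma e}^{\kappa(x)}
 =\mfs_p(g\cdot\theta_x)^{-1}\prod_{\substack{v\in L(x)^\vee\\ \bar v\neq0}}\pair{\bar v,e}^{p\,c(v)}.
\]
\end{theorem}

Thus a Borcherds product has a finite product expansion along each supersingular stratum. As at a cusp, the exponents are given by Fourier coefficients of $g$. The constant in front is a Shimura class.

We record two consequences in low dimension. The first concerns the numbers $(j(E)-j(E'))^{p+1}$, which also occur in de Shalit's formula for the $p$-adic periods of $X_0(p)$ \cite{deshalit}.

\begin{corollary}\label{cor:j}
Let $E,E'$ be non-isomorphic supersingular elliptic curves over $\F$, with $p\geq5$. In $\F_p^\times\otimes\Z[1/6]$,
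\[
 \big(j(E)-j(E')\big)^{-2(p+1)}=\mfs_p\Big((j(\tau)-744)\sum_{\phi\in\Hom(E,E')}q^{\deg\phi}\Big).
\]
\end{corollary}

The second returns to weight $1$. It shows that the agreement between Petersson products and Harris--Venkatesh pairings persists when one of the two forms is an arbitrary weakly holomorphic form.

\begin{corollary}\label{cor:one}
Let $U$ be a positive definite even lattice of rank $2$, with theta series $(\theta_\mu)_{\mu\in U^\vee/U}$. Let $(g_\mu)$ be a weakly holomorphic form of weight $1$ with the same transformation law and with integer coefficients, such that $g_0$ has no constant term. There are an integer $k\geq1$, a Galois number field $F\subset\C$, and a positive real number $\varepsilon\in F$ such that:
\begin{enumerate}[(a)]
\item $\displaystyle k\int^\reg\sum_\mu g_\mu(\tau)\overline{\theta_\mu(\tau)}\,\im(\tau)\,d\mu=\log\varepsilon$;
\item for all but finitely many primes $\mfp\mid p$ of $F$ whose Frobenius over $\Q$ is complex conjugation,
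\[
 \mfs_p\Big(\sum_\mu g_\mu(\tau)\theta_\mu(p\tau)\Big)^k=\varepsilon\bmod\mfp
 \qquad\text{in }\F_p^\times\otimes\Z[1/6].
\]
\end{enumerate}
\end{corollary}

Algebraicity results of type (a) are known from the work of Duke--Li \cite{dukeli}, Ehlen \cite{ehlen}, and Viazovska \cite{viazovska}. The new point is that the same number satisfies (b).

The proof of Theorem \ref{thm:product} has three steps. In Section \ref{sec:modular}, a finite Fourier transform and the residue theorem compute the change in $\mfs_p(g\cdot\theta_x)$ when $\sigma$ drops by one. In Section \ref{sec:periods}, we degenerate the period vector and find that the remaining terms change by the inverse factor. For a large lattice the supersingular locus is connected, so the formula holds up to one constant. In Section \ref{sec:proof}, the constant cancels between two embeddings of $L$ in the same large lattice. This last step uses Borcherds' embedding trick, in the algebraic form of \cite{hm}, which builds on \cite{bhy}. We also rely on the description of the supersingular locus by Howard--Pappas \cite{hp}. The first step differentiates a theta series with respect to its nebentypus, and is a tame relative of the weight derivatives used in \cite{bdgr}.

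We do not obtain the exotic cases of Zhang's conjecture. The method would apply to an exotic form only through an expression for it in terms of theta functions $\theta_z$ at algebraic points, and we know of none.

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\section{A formula for Shimura classes of theta series}\label{sec:modular}

\subsection{The regularized Shimura class}\label{sec:shimura}
Fix $p\geq5$. Let $r$ be the largest divisor of $p-1$ prime to $6$, and choose a surjective homomorphism $\lg:\F_p^\times\to\Z/r$. It identifies $\F_p^\times\otimes\Z[1/6]$ with $\Z/r$. Put $\zeta=e^{2\pi i/p}$ and $R=\Z[\zeta]/r$. In $R$ we have $p=1$ and $\lg(-1)=0$. Define
\[
 \lambda(s)=\sum_{b\in\F_p^\times}\lg(b)\zeta^{bs}\quad(s\in\F_p),\qquad\gamma_p=\lambda(1).
\]
Wilson's theorem and a change of variable give
\begin{equation}\label{eq:lambda}
 \lambda(0)=0,\qquad\lambda(s)=\gamma_p+\lg s\quad(s\neq0).
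\end{equation}

We use modular forms of level $\Gamma(p)$ over $R$ in the sense of Katz \cite{katz}, with poles allowed at the cusps. They carry the slash action of $\SL_2(\Z)$, which is generated by
$S=\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$ and
$T=\begin{psmallmatrix}1&1\\0&1\end{psmallmatrix}$.
By the $q$-expansion principle, a classical form with coefficients in $\Z[\zeta,1/p]$ reduces to such a form, compatibly with this action. Write $\CT$ for the constant term at $\infty$.

\begin{lemma}\label{lem:residue}
An $\SL_2(\Z)$-invariant form of weight $2$ over $R$ has constant term zero.
\end{lemma}

\begin{proof}
It descends to a form of level one. As $6$ is invertible, the ring of level one forms is $R[E_4,E_6,\Delta^{-1}]$. So the form is an $R$-linear combination of reductions of weight $2$ forms of level one in characteristic zero. These have constant term zero by the residue theorem.
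\end{proof}

Take the model of $X_1(p)$ on which $\infty$ is rational. The subcovering of $X_1(p)\to X_0(p)$ of degree $r$ is \'etale over $\Z[1/p]$ \cite[Corollary II.2.3]{mazur}. Over $\Z/r$ it defines, through $\lg$, a torsor under the structure sheaf of $X_0(p)$. This torsor is trivial on the affine curve $Y_0(p)$. Hence there is a function $h$ on $Y_1(p)_{\Z/r}$ with
\[
 h\big|\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}=h+\lg d
 \qquad\text{for }\begin{psmallmatrix}a&b\\c&d\end{psmallmatrix}\in\Gamma_0(p).
\]
For a weakly holomorphic form $G\in\Z(\!(q)\!)$ of weight $2$ on $\Gamma_0(p)$, define $\mfs_p(G)$ by
\begin{equation}\label{eq:shimura}
 \lg\mfs_p(G)=\CT(hG)+p\CT\big((h|S+\gamma_p)\,G|S\big).
\end{equation}

\begin{lemma}
The right side of \eqref{eq:shimura} is independent of $h$ and lies in $\Z/r$. On cusp forms it is the Serre duality pairing with the class of the above torsor.
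\end{lemma}

\begin{proof}
Adding to $h$ a function $h_0$ on $Y_0(p)$ adds the constant term of the trace of $h_0G$ to level one, which vanishes by Lemma \ref{lem:residue}.

Consider the automorphism $\zeta\mapsto\zeta^a$. It sends the expansion of $h|S$ to that of $h|\beta S$, where $\beta\equiv\begin{psmallmatrix}a&0\\0&a^{-1}\end{psmallmatrix}\bmod p$. This is $h|S-\lg a$. It sends $\gamma_p$ to $\gamma_p+\lg a$ and fixes $G|S$. So it fixes the right side of \eqref{eq:shimura}.

Finally, the expansions $h$ and $h|S+\gamma_p$ compare the trivialization on $Y_0(p)$ with trivializations on the formal neighborhoods of the two cusps. They form a \v{C}ech cocycle for the torsor, and \eqref{eq:shimura} is the sum of its residues against $G\,dq/q$.
\end{proof}

The element $\mfs_p(G)\in\F_p^\times\otimes\Z[1/6]$ does not depend on $\lg$. On cusp forms we recover the Shimura class of \cite{hv}, up to the universal sign involved in Serre duality, which we fix by \eqref{eq:shimura}. The constant $\gamma_p$ is the derivative of a Gauss sum at the trivial character. It plays the role that Euler's constant plays in Theorem \ref{thm:main}(a).

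\subsection{Passing to an isotropic line}
Let $(\Omega,\sq)$ be the nonsplit nondegenerate quadratic space of dimension $2\sigma$ over $\F_p$. Its Gauss sums are $\sum_\nu\zeta^{b\sq(\nu)}=-p^\sigma$ for $b\neq0$. An \emph{$\Omega$-form} is a family $(G_\nu)_{\nu\in\Omega}$ of weakly holomorphic forms $G_\nu\in\Z(\!(q^{1/p})\!)$ of weight $2$ such that
\begin{equation}\label{eq:weil}
 G_\nu|T=\zeta^{\sq(\nu)}G_\nu,\qquad
 G_\nu|S=-p^{-\sigma}\sum_{\nu'}\zeta^{-\pair{\nu,\nu'}}G_{\nu'}.
\end{equation}
This is the Weil representation of $\SL_2(\F_p)$ attached to $\Omega$. For a totally isotropic subspace $I$, the form $G_I=\sum_{\nu\in I}G_\nu$ is invariant under $\Gamma_0(p)$. Put $m(\nu)=\CT G_\nu$, which vanishes unless $\sq(\nu)=0$. The trace of $G_0$ to level one is $G_0-p^{1-\sigma}\sum_{\sq(\nu)=0}G_\nu$. Its constant term vanishes, so
\begin{equation}\label{eq:degree}
 \sum_{\nu\neq0}m(\nu)=(p^{\sigma-1}-1)\,m(0).
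\end{equation}

Suppose that $\sigma\geq2$, and let $\nu_0\neq0$ be isotropic. Choose a decomposition
\begin{equation}\label{eq:witt}
 \Omega=\F_p\nu_0\oplus\Omega'\oplus\F_p\nu_\infty,\qquad
 \sq(a\nu_0+z+d\nu_\infty)=ad+\sq(z).
\end{equation}
The space $\Omega'$ is again nonsplit. Define elements of $\F_p^\times$ by
\begin{equation}\label{eq:AB}
 A=\prod_{a\in\F_p^\times}a^{m(a\nu_0)},\qquad
 B=\prod_{\pair{\nu,\nu_0}\neq0}\pair{\nu,\nu_0}^{m(\nu)}.
\end{equation}

\begin{proposition}\label{prop:modular}
For every $\Omega$-form, $\mfs_p(G_{\F_p\nu_0})=\mfs_p(G_0)\cdot A/B$.
\end{proposition}

\begin{proof}
For $\varphi:\Omega\to R$ put $G[\varphi]=\sum_\nu\varphi(\nu)G_\nu$. Since $p=1$ in $R$, we have $G[\varphi]|S=G[\hat\varphi]$, where
\[
 \hat\varphi(\nu')=-\sum_\nu\varphi(\nu)\zeta^{-\pair{\nu,\nu'}}.
\]
In particular $\widehat{1_I}=-1_{I^\perp}$. For $I$ totally isotropic, set
\[
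 H_I=hG_I+\sum_{b\in\F_p}(h|ST^b+\gamma_p)\,G_I|ST^b.
\]
This form is $T$-invariant, and $\CT H_I=\lg\mfs_p(G_I)$. If $bb'\equiv-1\bmod p$, then $ST^bS=\beta ST^{b'}$ for some $\beta\in\Gamma_0(p)$ whose lower right entry is congruent to $b$. Also $S^2=-1$ acts trivially. Therefore
\[
 H_I|S-H_I=\gamma_p(G_I-G_I|S)-\sum_{b'\neq0}\lg(b')\,G_I|ST^{b'}=G[u_I],
\]
where $u_I=\gamma_p1_I+(\gamma_p+\lambda\circ\sq)1_{I^\perp}$. From now on $I=\F_p\nu_0$. Then
\begin{equation}\label{eq:cocycle}
 (u_0-u_I)(\nu)=
 \begin{cases}
  \gamma_p+\lambda(\sq(\nu))&\text{if }\pair{\nu,\nu_0}\neq0,\\
  -\gamma_p&\text{if }\nu\in I\setminus\{0\},\\
  0&\text{otherwise.}
 \end{cases}
\end{equation}

Define an even function supported on the isotropic vectors by
\[
 \varphi(\nu)=
 \begin{cases}
  \lg\pair{\nu,\nu_0}&\text{if }\sq(\nu)=0\text{ and }\pair{\nu,\nu_0}\neq0,\\
  -\lg a&\text{if }\nu=a\nu_0\text{ with }a\neq0,\\
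  0&\text{otherwise.}
 \end{cases}
\]
We claim that $\hat\varphi-\varphi=u_0-u_I$. Write $\nu'=a'\nu_0+z'+d'\nu_\infty$, so that $d'=\pair{\nu',\nu_0}$. The isotropic vectors with $d\neq0$ are those with $a=-\sq(z)/d$, and hence
\[
 \hat\varphi(\nu')=\lambda(d')-\sum_{d\neq0}\lg(d)\,\zeta^{a'd}\sum_{z\in\Omega'}\zeta^{-d'\sq(z)/d+\pair{z,z'}}.
\]
If $d'\neq0$, completing the square shows that the inner sum is $-\zeta^{d\sq(z')/d'}$ in $R$. By \eqref{eq:lambda},
\[
 \hat\varphi(\nu')=\lambda(d')+\lambda(\sq(\nu')/d')=\varphi(\nu')+\gamma_p+\lambda(\sq(\nu')),
\]
whether or not $\sq(\nu')$ vanishes. If $d'=0$, the inner sum is $1$ for $z'=0$ and $0$ otherwise. So $\hat\varphi$ vanishes on $I^\perp\setminus I$, and $\hat\varphi(a'\nu_0)=-\lambda(a')$. Comparison with \eqref{eq:cocycle} proves the claim.

It follows that $H_I-H_0+G[\varphi]$ is invariant under $S$ and $T$. Its constant term is $\lg\mfs_p(G_I)-\lg\mfs_p(G_0)+\lg(B/A)$, and this is zero by Lemma \ref{lem:residue}.
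\end{proof}

\section{Leading terms of Borcherds products}

\subsection{Special divisors}\label{sec:special}
Put $V=L\otimes\Q$. The level group of $\cM$ is the intersection of $\GSpin(V)(\A_f)$ with the units of the Clifford algebra of $L\otimes\widehat\Z$, and we regard $\cM$ as a stack. We use the following facts from \cite[\S\S4--5]{madapusi}, \cite[\S4]{aghm}, and \cite[\S6]{hm}.

\begin{enumerate}
\item[(G1)] The bundle $\omega$ is an isotropic line in a vector bundle $\mathbf V_\dR$ with a perfect quadratic form and a connection. For connected $X\to\cM$, the sets $L_\mu(X)$ together form a positive definite lattice $\wt L(X)$. Each $v\in\wt L(X)$ has a horizontal realization $v_\dR$ in $\mathbf V_\dR$, orthogonal to $\omega$. Realization is additive and preserves the quadratic form.

\item[(G2)] The finite unramified $\cM$-stack $\cZ(m,\mu)$ classifies the $v\in L_\mu$ with $Q(v)=m>0$. \'Etale locally at $x$, it is the disjoint union of Cartier divisors $\cZ(v)$, one for each such $v\in L_\mu(x)$. Let $J_v$ be the ideal of $\cZ(v)$. By the crystalline property of $\mathbf V_\dR$, the section $v_\dR$ extends canonically to a section $\tilde v$ modulo $J_v^2$. The obstruction $[\tilde v,\cdot\,]$ to deforming $v$ generates $\omega^{-1}\otimes J_v/J_v^2$ \cite[\S6.5]{hm}.

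\item[(G3)] Let $P$ be a positive definite even unimodular lattice. There is a morphism $\iota$ from $\cM$ to the model for $L\oplus P$, with $\iota^*\omega=\omega$. The de Rham and crystalline realizations pull back to the orthogonal sums of those for $L$ with the constant objects defined by $P$. Moreover $(L\oplus P)_\mu(\iota x)=L_\mu(x)\times P$.
\end{enumerate}

A \emph{normalized equation} for $\cZ(v)$ is a section $f_v$ of $\omega^{-1}\otimes J_v$ lifting the obstruction. It is unique up to multiplication by $1+J_v$, so \eqref{eq:leading} is well defined. Over $\C$ one may take $f_v(\xi)=[v,\xi]$. In the situation of (G3), additivity of the obstruction shows that
\begin{equation}\label{eq:restrict}
 \iota^*f_{v+u}\text{ is a normalized equation for }\cZ(v)\qquad(v\neq0,\ u\in P).
\end{equation}

We also need leading terms in families. Let $\psi$ have weight $c(0,0)$ and divisor $\cZ(g)$. Let $X\to\cM$ be a morphism with $X$ regular, and let $\cV\subset\wt L(X)$ be a subgroup. Assume that $f_v|_X\neq0$ for every geometric point $x$ of $X$ and every $v\in\wt L(x)\setminus\cV$ with $c(v)\neq0$. For $0\neq v\in\cV$, the ambiguity in $f_v$ is a function equal to $1$ on $X$. Hence the local expressions
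\[
 \psi_X^*=\Big(\psi\prod_{0\neq v\in\cV}f_v^{-c(v)}\Big)\Big|_X
\]
glue to a rational section of a power of $\omega$ on $X$. Near $x$,
\begin{equation}\label{eq:family}
 \psi_X^*=\Psi\prod_{v\in\wt L(x)\setminus\cV}(f_v|_X)^{c(v)},
\end{equation}
where $\Psi$ is a local generator of $\omega^{\kappa(x)}$ with $\Psi(x)=\psi^*(x)$.

\subsection{The section $\psi$}\label{sec:psi}
Let $P_1$ and $P_2$ be the Niemeier lattices with root systems $A_2^{12}$ and $A_1^{24}$. They have $72$ and $48$ roots, so
\begin{equation}\label{eq:niemeier}
 \theta_{P_1}-\theta_{P_2}=24\Delta.
\end{equation}
The lattices $L\oplus P_i$ are indefinite, with the same signature and discriminant form. Their rank exceeds the number of generators of $D$ by at least $24$. By \cite[Theorems 1.13.2 and 1.14.2, Corollary 1.13.5]{nikulin}, there is an isometry between them inducing the identity on $D$, and they split off two hyperbolic planes. Identify both with one lattice $L^\dia$, with model $\cM^\dia$. By (G3) we have two morphisms
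\[
 \iota_1,\iota_2:\cM\longrightarrow\cM^\dia.
\]
Since $L^\dia$ splits off a hyperbolic plane, the spinor norm maps its level group onto $\widehat\Z^\times$. In particular $\cM^\dia(\C)$ is connected.

Given $g\in24M_L^!$, put $g^\dia=g/(24\Delta)\in M^!_{L^\dia}$, with coefficients $c^\dia$. For any lattice of signature $(n,2)$, our conventions for the theta lift are
\[
 \theta_{z,\mu}(\tau)=\im(\tau)\sum_{v\in\mu+L}q^{Q(v)}e^{4\pi\im(\tau)Q(v_z)},
\]
where $v_z$ is the projection to the negative plane of $z$. The symbol $\int^\reg$ is the constant term at $s=0$ of the integral against $\im(\tau)^{-s}d\mu$, as in \cite[\S6]{borcherds}.

\begin{lemma}\label{lem:large}
There is a rational section $\psi^\dia$ of $\omega^{c^\dia(0,0)}$ on $\cM^\dia_\Q$ such that
\begin{equation}\label{eq:arch}
 \log\|\psi^{\dia*}(z)\|^2+\int^\reg g^\dia\cdot\theta_z\,d\mu
\end{equation}
is independent of $z\in\cM^\dia(\C)$. For each $p\nmid6|D|$, its product with a suitable power of $p$ has divisor $\cZ(g^\dia)$ on $\cM^\dia$.
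\end{lemma}

\begin{proof}
Apply \cite[Theorem 13.3]{borcherds} to $2g^\dia$. This gives a meromorphic form of weight $c^\dia(0,0)$, with a character and with divisor $\cZ(g^\dia)(\C)$, for which \eqref{eq:arch} is constant off the special divisors occurring in $\cZ(g^\dia)$. The character is trivial on the connected discriminant kernel $\wt{\mathrm{SO}}{}^+(L^\dia)$. Indeed, this group is perfect for any even lattice containing two hyperbolic planes and a unimodular sublattice of rank at least $6$ \cite[Theorem 1.7]{ghs}.

The contribution of a vector $v$ to the integral over $\im\tau\geq1$ is zero if $v_z=0$. As $v_z$ tends to zero through nonzero values, it is
\[
 c^\dia(v)\int_1^\infty e^{4\pi tQ(v_z)}\frac{dt}t
 =-c^\dia(v)\log\big(4\pi e^\gamma|Q(v_z)|\big)+o(1)
 =-c^\dia(v)\log\|f_v\|^2+o(1).
\]
Here we used $Q(v_z)=|[v,\xi]|^2/[\xi,\bar\xi]$ for $\xi$ spanning $\omega_z$. These terms are the only discontinuities of the integral, by the proof of \cite[Theorem 6.2]{borcherds}. So \eqref{eq:arch} is constant everywhere.

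By Koecher's principle, the form is algebraic and $\cM^\dia_\C$ has only constant regular functions. The line bundle $\omega^{c^\dia(0,0)}(-\cZ(g^\dia))$ therefore has a one-dimensional space of sections over $\C$, and hence over $\Q$. Let $\psi^\dia$ be a generator. By \cite[Theorem A]{hm}, for some $N\geq1$ there is a rational section of $\omega^{Nc^\dia(0,0)}$ with divisor $N\cZ(g^\dia)$ on $\cM^\dia$. It is a rational multiple of $(\psi^\dia)^N$. Thus $\operatorname{div}\psi^\dia-\cZ(g^\dia)$ has the same multiplicity along all components of the special fiber. That fiber is reduced, so a power of $p$ removes the difference.
\end{proof}

Apply the construction \eqref{eq:family} to $\iota_i:\cM\to\cM^\dia$ with $\cV=P_i$. Its hypothesis holds by \eqref{eq:restrict}. Call the resulting sections $\psi_1,\psi_2$, and define
\[
 \psi=\psi_1/\psi_2.
\]
This section is defined over $\Q$ and does not change when $\psi^\dia$ is rescaled. At a given $p$ we may therefore assume that $\psi^\dia$ has divisor $\cZ(g^\dia)$. By \eqref{eq:niemeier},
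\begin{equation}\label{eq:coeff}
 \sum_{u\in P_1}c^\dia(v+u)-\sum_{u\in P_2}c^\dia(v+u)=c(v).
\end{equation}
Together with \eqref{eq:restrict} and \eqref{eq:family}, this shows that $\psi$ has weight $c(0,0)$ and divisor $\cZ(g)$, and that at every geometric point
\begin{equation}\label{eq:quotient}
 \psi^*(x)=\psi^{\dia*}(\iota_1x)\big/\psi^{\dia*}(\iota_2x).
\end{equation}
Since $\theta_{\iota_iz}=\theta_z\theta_{P_i}$, Theorem \ref{thm:main}(a) follows from \eqref{eq:arch} and \eqref{eq:quotient}.

\section{Supersingular periods}\label{sec:periods}

\subsection{The supersingular locus}\label{sec:ss}
Let $W$ be the ring of Witt vectors of $\F$. A \emph{vertex lattice} in a quadratic space over $\Q_p$ is a lattice $\Lambda$ with $p\Lambda\subset\Lambda^\vee\subset\Lambda$. We use the following results of Howard--Pappas \cite[Theorems A and D, \S\S5--7]{hp}. The local statements are summarized in \cite[\S2]{lizhu}.

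\begin{enumerate}
\item[(H1)] There is a positive definite space $V'$ with $V'\otimes\A_f^p=V\otimes\A_f^p$ such that the supersingular locus is
\[
 \GSpin(V')(\Q)\backslash\RZ\times\GSpin(V)(\A_f^p)/K^p.
\]
Here $K^p$ is the level group away from $p$, and $\RZ=\bigsqcup_{i\in\Z}\RZ^{(i)}$ is the reduced Rapoport--Zink space. Each $\RZ^{(i)}$ is connected and locally of finite type over $\F$. A group element shifts $i$ by the $p$-adic valuation of its spinor norm.

\item[(H2)] Regard $x\in\RZ^{(0)}(\F)$ as the point $(x,1)$ of $\cM$. Then $L(x)$ is a lattice in $V'$ which agrees with $L$ away from $p$, compatibly with the cosets $\mu$, and $\Lambda_x=L(x)^\vee\otimes\Z_p$ is a vertex lattice. The crystalline realization $M_x$ is a self-dual lattice between $\Lambda_x^\vee\otimes W$ and $\Lambda_x\otimes W$. If $\Phi$ is the Frobenius fixing $V'$, then $\omega_x$ is the image of $p\Phi^{-1}M_x$ in $M_x/pM_x=\mathbf V_{\dR,x}$.

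\item[(H3)] For a vertex lattice $\Lambda\subset V'\otimes\Q_p$, the space $\Omega=\Lambda/\Lambda^\vee$ is nonsplit of dimension $2\sigma\geq2$. The points of $\RZ^{(0)}$ with $\Lambda_x\subset\Lambda$ form a smooth connected projective variety $X_\Lambda$ of dimension $\sigma-1$. The elements of $\Lambda^\vee$ are endomorphisms of the $p$-divisible group over all of $X_\Lambda$. The rule
\[
 x\longmapsto\cL_x=\Phi^{-1}M_x/(\Lambda^\vee\otimes W)\subset\Omega\otimes\F
\]
identifies $X_\Lambda$ with a component of the variety of Lagrangians $\cL$ with $\dim(\cL\cap\Phi\cL)=\sigma-1$. One has $\cL_x\cap\Omega=\Lambda_x^\vee/\Lambda^\vee$. Every irreducible component of $\RZ^{(0)}$ is some $X_\Lambda$.
\end{enumerate}
The pointwise assertions apply to every supersingular point, after changing the identification in (H1).

Take $\Lambda=\Lambda_x$, so that $\cL_x$ contains no nonzero rational vector. By \cite[\S3]{ogus}, the intersection $\bigcap_{i=0}^{\sigma-1}\Phi^i\cL_x$ is a line. A \emph{period vector} of $x$ is a vector $e$ such that $\Phi^{\sigma-1}e$ spans this line. The vectors $e,\Phi e,\dots,\Phi^{2\sigma-1}e$ then form a basis of $\Omega_x\otimes\F$, and the first $\sigma$ of them span $\cL_x$. It follows that
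\[
 \pair{e,\Phi^\sigma e}\neq0,\qquad\pair{\nu,e}\neq0\quad\text{for }0\neq\nu\in\Omega_x.
\]

For general $\Lambda$, define a map of bundles on $X_\Lambda$ by
\[
 \xi:\Omega\otimes\cO\longrightarrow\mathbf V_\dR,\qquad\xi_{\bar u}=(pu)_\dR\quad(u\in\Lambda).
\]
By (H2), its fiber at $x$ has kernel $\Phi\cL_x$ and maps $\cL_x$ onto $\omega_x$. As $X_\Lambda$ is reduced, $\xi$ induces an isomorphism of line bundles
\[
 \cL/(\cL\cap\Phi\cL)\cong\omega.
\]
This is compatible with shrinking $\Lambda$, and it defines the vector $\xi_e$ of Theorem \ref{thm:product}.

\begin{lemma}\label{lem:obstruction}
Let $x\in X_\Lambda(\F)$, and let $v\in\wt L(x)$ have nonzero image $\bar v$ in $\Omega=\Lambda/\Lambda^\vee$. Let $w$ be a section of $\cL$ near $x$ such that $\xi_w$ generates $\omega$. On $X_\Lambda$,
\[
 f_v(\xi_w)\equiv\pair{\bar v,w}\not\equiv0\pmod{\mfm_x^2}.
\]
\end{lemma}

\begin{proof}
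Restrict to a tangent vector $\Spec\F[\epsilon]\to X_\Lambda$ at $x$. There $f_v=[\tilde v,\cdot\,]$, where $\tilde v$ is the horizontal extension of $v_\dR$. Write $w=\sum b_i\bar u_i$ with $u_i\in\Lambda$ and $b_i\in\F[\epsilon]$. The sections $(pu_i)_\dR$ are horizontal, so their pairings with $\tilde v$ may be computed at $x$. By (G1),
\[
 f_v(\xi_w)=\sum b_i[v,pu_i]=\pair{\bar v,w}.
\]

A first order deformation $l\mapsto l+\epsilon\dot l$ of the Lagrangian $\cL_x$ is the same as an alternating form $\beta(l,l')=\pair{\dot l,l'}$ on $\cL_x$. Along $X_\Lambda$, the subbundle $\cL\cap\Phi\cL$ stays inside $\Phi\cL$, which is isotropic and constant to first order. So $\beta$ vanishes on the hyperplane $\cL_x\cap\Phi\cL_x$. The forms with this property make up a space of dimension $\sigma-1$, which must therefore be the whole tangent space of $X_\Lambda$. Now $\bar v$ is a nonzero vector of this hyperplane and $w(x)$ lies outside it. Hence $\beta(w(x),\bar v)\neq0$ for some tangent vector $\beta$.
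\end{proof}

\subsection{Degeneration of the period vector}
In this subsection $g\in M_L^!$ is arbitrary, and $\psi$ is any rational section of $\omega^{c(0,0)}$ with divisor $\cZ(g)$ on $\cM$. For supersingular $x$ and $\nu\in\Omega_x$, put
\[
 G_\nu=\sum_\mu g_\mu\sum_{v}q^{Q(v)},
\]
where $v$ runs through the class $(\mu,\nu)$ of $L(x)^\vee/L(x)$. The theta series of $L(x)$ transforms under the tensor product of the Weil representations of $D$ and $\Omega_x$, and pairing with $g$ removes the first factor. So $(G_\nu)$ is an $\Omega_x$-form, with
\[
 G_0=g\cdot\theta_x,\qquad m(\nu)=\sum_{\bar v=\nu}c(v),\qquad m(0)=\kappa(x).
\]
Writing $\kappa=\kappa(x)$, define
\begin{equation}\label{eq:N}
 \cN(x)=\left(\frac{\psi^*(x)}{\xi_e^\kappa}\right)^{p+1}\pair{e,\Phi^\sigma e}^\kappa\prod_{\nu\neq0}\pair{\nu,e}^{-p\,m(\nu)}\in\F^\times.
\end{equation}
By \eqref{eq:degree}, its degree in $e$ is $\kappa\big({-(p+1)}+(p^\sigma+1)-p(p^{\sigma-1}-1)\big)=0$. Thus $\cN(x)$ does not depend on $e$.

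Fix a vertex lattice $\Lambda$ with $\sigma\geq2$. Let $X^\circ\subset X\subset X_\Lambda$ be the open sets on which $\cL\cap\Omega$ has dimension $0$ and at most $1$, respectively. By (H3), the complement of $X$ has codimension at least $2$. All points of $X^\circ$ have the same lattice $L(x)$, and so the same $\Omega$-form. Below, $m(\nu)$ and $\kappa$ refer to this form.

\begin{proposition}\label{prop:geometric}
The function $\cN$ is constant on $X^\circ$. If $x\in X^\circ$, and $x'\in X$ has $\cL_{x'}\cap\Omega=\F_p\nu_0$ with $\nu_0\neq0$, then
\[
 \cN(x')=\pm\,\cN(x)\cdot B/A,
\]
with $A$ and $B$ as in \eqref{eq:AB}.
\end{proposition}

\begin{proof}
Apply \eqref{eq:family} on $X$, with $\cV$ the lattice $\wt L(x)$ common to the points of $X^\circ$. The hypothesis holds by Lemma \ref{lem:obstruction}. We get a section $\psi_X^*$ of $\omega^\kappa$ whose value at $x\in X^\circ$ is $\psi^*(x)$.

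At $x'$ use the decomposition \eqref{eq:witt}. We have $\Omega_{x'}=\Omega'$, and the Lagrangian of $x'$ in $\Omega'\otimes\F$ is $\cL'=\cL_{x'}/\F\nu_0$. Since $\cL'\cap\Phi^{\sigma-1}\cL'=0$, the intersection $\bigcap_{i<\sigma}\Phi^i\cL_{x'}$ is $\F\nu_0$. Thus $\bigcap_{i<\sigma}\Phi^i\cL$ has rank one at every point of $X$, and is a line subbundle. On the perfection of $X$, define $e$ locally by requiring $\Phi^{\sigma-1}e$ to generate it. Formula \eqref{eq:N} then shows that $\cN^{p^{\sigma-1}}$ is an invertible regular function on $X^\circ$.

Choose a section $w_0$ of $\cL$ near $x'$ such that $\xi_{w_0}$ generates $\omega$. By Lemma \ref{lem:obstruction}, there is a formal curve $\Spec\F[\![t]\!]\to X$ through $x'$ on which $\pair{\nu_0,w_0}=t$. Its generic point lies in $X^\circ$. Let $(\cR,\mfm)$ be the perfection of $\F[\![t]\!]$, a valuation ring. Write $a\sim b$ if $a/b\in1+\mfm$. We compute each factor of $\cN$ along this curve.

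\emph{The period vector.} Scale $e$ so that
\[
 e=\nu_0+sz+d\nu_\infty,
\]
where $s,d\in\mfm$ and $z\in\Omega'\otimes\cR$ has nonzero reduction $e'$. Here $s\neq0$, since $e$ is not orthogonal to $\Omega'$. As $e$ is isotropic, $d=-s^2\sq(z)$. Hence
\[
 w=(e-\Phi e)/s
\]
is integral and reduces to $e'$. For $0\leq i\leq\sigma-2$ we have $\Phi^iw\in\cL$, and so $\Phi^ie'\in\cL'$. Therefore $e'$ is a period vector of $x'$. Next,
\[
 \pair{e,\Phi^ie}=d+d^{p^i}+s^{1+p^i}\pair{z,\Phi^iz}.
\]
This vanishes for $i=\sigma-1$. Using first $i=\sigma-1$ and then $i=\sigma$, we obtain
\begin{equation}\label{eq:d}
 d\sim-s^{1+p^{\sigma-1}}\pair{e',\Phi^{\sigma-1}e'},\qquad\pair{e,\Phi^\sigma e}\sim d.
\end{equation}

\emph{The leading term.} The section $\xi_w$ generates $\omega$ and reduces to $\xi_{e'}$. Since $\Phi e\in\Phi\cL$, we have $\xi_e=s\xi_w$. Write $w=uw_0+w_1$ with $u\in\cR^\times$ and $w_1\in\cL\cap\Phi\cL$. The pairing of $\nu_0$ with $\cL$ is divisible by $t$, so its pairing with $\Phi\cL$ is divisible by $t^p$. Hence $\pair{\nu_0,w}\sim ut$. For $v\in\wt L(x')$ with $\bar v=a\nu_0\neq0$, Lemma \ref{lem:obstruction} now gives
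\[
 f_v(\xi_w)\sim aut\sim a\pair{\nu_0,w}\sim ad/s.
\]
The multiplicities at $x'$ are $m'(\nu')=\sum_{a\in\F_p}m(a\nu_0+\nu')$. Put $\kappa'=\kappa(x')=m'(0)$. By \eqref{eq:family},
\begin{equation}\label{eq:psi}
 \frac{\psi_X^*}{\xi_e^\kappa}\sim A\,d^{\kappa'-\kappa}s^{-\kappa'}\,\frac{\psi^*(x')}{\xi_{e'}^{\kappa'}}.
\end{equation}

\emph{The finite product.} For $0\neq\nu\in\Omega$,
\[
 \pair{\nu,e}\sim
 \begin{cases}
  \pair{\nu,\nu_0}&\text{if }\pair{\nu,\nu_0}\neq0,\\
  s\pair{\nu',e'}&\text{if }\nu=a\nu_0+\nu'\text{ with }0\neq\nu'\in\Omega',\\
  ad&\text{if }\nu=a\nu_0.
 \end{cases}
\]
Using \eqref{eq:degree} for $\Omega'$, we get
\begin{equation}\label{eq:finite}
 \prod_{\nu\neq0}\pair{\nu,e}^{m(\nu)}\sim AB\,d^{\kappa'-\kappa}s^{(p^{\sigma-2}-1)\kappa'}\prod_{\nu'\neq0}\pair{\nu',e'}^{m'(\nu')}.
\end{equation}

Substitute \eqref{eq:psi}, \eqref{eq:finite}, and $\pair{e,\Phi^\sigma e}\sim d$ into \eqref{eq:N}. The powers of $A$ and $B$ combine to $A^{p+1}(AB)^{-p}=A/B$. The powers of $d$ and $s$ combine to $(d/s^{1+p^{\sigma-1}})^{\kappa'}$. By \eqref{eq:d}, along the curve we have
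\begin{equation}\label{eq:limit}
 \cN\sim(-1)^{\kappa'}\,\cN(x')\cdot A/B.
\end{equation}

Near $x'$, the complement of $X^\circ$ is contained in the smooth divisor $\pair{\nu_0,w_0}=0$, which our curve meets transversally. So \eqref{eq:limit} shows that $\cN^{p^{\sigma-1}}$ has neither a zero nor a pole near $x'$. This holds for every $x'\in X\setminus X^\circ$. The function therefore has trivial divisor on the smooth connected projective variety $X_\Lambda$, and is constant. Its value is given by \eqref{eq:limit}.
\end{proof}

\section{Proof of the product formula}\label{sec:proof}

The factors in Propositions \ref{prop:modular} and \ref{prop:geometric} are inverse to each other. This gives Theorem \ref{thm:product} up to a constant on $\cM^\dia$.

\begin{proposition}\label{prop:constant}
Scale $\psi^\dia$ to have divisor $\cZ(g^\dia)$ on $\cM^\dia$, and let $\cN^\dia$ be the function \eqref{eq:N} for $\psi^\dia$. Then
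\[
 \delta(x)=\cN^\dia(x)\,\mfs_p(g^\dia\cdot\theta_x)\in\F^\times\otimes\Z[1/6]
\]
is constant on the supersingular locus of $\cM^\dia$.
\end{proposition}

\begin{proof}
For $x\in\RZ^{(0)}(\F)$, the value $\delta(x)$ depends only on $\Lambda_x$. This is Proposition \ref{prop:geometric} if $\sigma\geq2$, and for $\sigma=1$ the variety $X_\Lambda$ is a point. Suppose that $\Lambda_{x'}$ has index $p$ in $\Lambda_x$. In terms of the $\Omega$-form of $x$, we have $g^\dia\cdot\theta_{x'}=G_{\F_p\nu_0}$, where $\F_p\nu_0=\Lambda_{x'}^\vee/\Lambda_x^\vee$. The two propositions give $\delta(x')=\delta(x)$, since signs vanish after inverting $6$.

The vertex lattices contained in $\Lambda$ correspond to the totally isotropic subspaces of $\Lambda/\Lambda^\vee$. So every inclusion of vertex lattices is a chain of inclusions of index $p$. Each vertex lattice equals $\Lambda_x$ for some $x$, by the dimension formula in (H3). Hence $\delta$ is constant on every $X_\Lambda$, and so on the connected scheme $\RZ^{(0)}$.

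It remains to see that $\RZ^{(0)}$ maps onto the supersingular locus. Take a point $(x,a)$ in (H1). The spinor norm maps $\GSpin(V')(\Q)$ onto $\Q_{>0}$, and maps $K^p$ onto $\prod_{\ell\neq p}\Z_\ell^\times$. We may therefore assume that $x\in\RZ^{(0)}$ and that $a$ has spinor norm one. The space $V'\otimes\Q_p$ is isotropic, so $\Spin(V')(\Q)$ is dense in $\Spin(V')(\A_f^p)$ by strong approximation. This group preserves $\RZ^{(0)}$, and we may use it to move $a$ into $K^p$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:product}]
Let $\psi$ be the section of Section \ref{sec:psi}, where its divisor and Theorem \ref{thm:main}(a) were established. Let $x\in\cM(\F)$ be supersingular. By (G3), the points $\iota_1x$ and $\iota_2x$ are supersingular and have the same $\Omega$, $e$, and $\xi_e$ as $x$. If $(G_\nu)$ is the $\Omega$-form of $g$ at $x$, then that of $g^\dia$ at $\iota_ix$ is $(G_\nu\theta_{P_i}/24\Delta)$. By \eqref{eq:niemeier}, the difference of these two forms is $(G_\nu)$. With \eqref{eq:quotient} and Proposition \ref{prop:constant}, this gives
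\[
 \cN(x)\,\mfs_p(g\cdot\theta_x)=\delta(\iota_1x)/\delta(\iota_2x)=1,
\]
which is Theorem \ref{thm:product}.

If $\sigma=1$, then $\Omega_x$ is anisotropic, so $m(\nu)=0$ for $\nu\neq0$. Let $u\in L(x)\cap pL(x)^\vee$ be such that $u/p$ has nonzero class in $\Omega_x$. This class is $e+\Phi e$ for a period vector $e$, because $\Omega_x\otimes\F=\cL_x\oplus\Phi\cL_x$. Then $u_\dR=\xi_e$, and $Q(u)/p$ reduces to $\pair{e,\Phi e}$. So the norm of the introduction is well defined and is given by $\|\xi_e\|^2=\pair{e,\Phi e}$. Hence $\cN(x)=\|\psi^*(x)\|^2$, and Theorem \ref{thm:main}(b) follows.
\end{proof}

For the corollaries we use the standard description of the case $V=(M_2(\Q),\det)$. The Shimura variety parametrizes pairs of elliptic curves with level structure, and special endomorphisms are quasi-homomorphisms from the first curve to the second, with $Q=\deg$. A pair of supersingular curves is superspecial, since its lattice of homomorphisms has discriminant $p^2$.

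\begin{proof}[Proof of Corollary \ref{cor:j}]
Take $L=M_2(\Z)$ and $g=24(j-744)$. The product attached to $j-744$ by \cite[Theorem 13.3]{borcherds} is $j(z_1)-j(z_2)$, up to a constant of absolute value one. Hence $\psi=\pm(j(z_1)-j(z_2))^{48}$. At $x=(E,E')$ there is no vector of norm $1$, so $\kappa(x)=0$ and $\psi^*(x)=\psi(x)$. Apply Theorem \ref{thm:main}(b) and take $24$th roots.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
The space $U\otimes\Q$ is an imaginary quadratic field $K\subset\C$ with a positive multiple of its norm form. Choose elliptic curves $E_i\cong\C/\mathfrak a_i$ over $\overline\Q$, where $\mathfrak a_1,\mathfrak a_2\subset K$ are lattices whose covolumes have that ratio. Then $U\otimes\Q=\Hom(\overline{E}_1,E_2)\otimes\Q$, where the bar denotes the complex conjugate curve. Let
\[
 V=\Hom_\Q\big(H_1(E_1,\Q),H_1(E_2,\Q)\big)\cong(M_2(\Q),\det).
\]
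Composition with conjugation $E_1(\C)\to\overline E_1(\C)$ identifies $U(-1)=(U,-Q)$ with a lattice in the plane of $K$-antilinear maps. In the orthogonal plane of $K$-linear maps, choose a lattice $P$ with an orthogonal basis of norms $6a$ and $6b$, for positive integers $a,b$. Put $L=U(-1)\oplus P$.

Euler's series for $\eta$ shows that $\eta(a\tau)\eta(b\tau)=\varphi\cdot\theta_P$ for a constant vector $\varphi$, where $\theta_P$ is now vector valued. Averaging $\varphi/(\eta(a\tau)\eta(b\tau))$ over $\SL_2(\Z)$ gives a weakly holomorphic form $g'$ of weight $-1$ with $g'\cdot\theta_P=1$. The space of weakly holomorphic forms of this weight and type has a basis with integer coefficients \cite{mcgraw}. So we may choose $g'$ with coefficients in $24\Z$ and with $g'\cdot\theta_P=k$, a positive integer.

Let $\psi$ be the section attached to $g\otimes g'\in24M_L^!$, and let $z$ be the point $(E_1,E_2)$. Then $\kappa(z)=k\CT g_0=0$, so $\alpha=\psi^*(z)$ is a nonzero algebraic number. Put $\varepsilon=(\alpha\bar\alpha)^{-1}$. Since $\theta_z=\im(\tau)\,\overline{\theta_U}\otimes\theta_P$, part (a) is Theorem \ref{thm:main}(a).

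Choose a sufficiently divisible integer $N$. Let $F\supset K(\alpha)$ be a Galois number field over which $z$, the curves $E_1,\overline E_1,E_2$, their $N$-torsion points, and all homomorphisms between them are defined. Let $\mfp\mid p$ be a large prime whose Frobenius is complex conjugation, and let $x$ be the reduction of $z$. The prime $p$ is inert in $K$, so $x$ is superspecial.

The reduction of $\overline E_1$ is the Frobenius twist of the reduction of $E_1$. Let $\pi$ be the relative Frobenius between them. On Tate modules away from $p$, the map $\pi$ differs from complex conjugation by an element of $\mathrm{Gal}(\overline\Q/F)$, which acts $K$-linearly and trivially modulo $N$. Hence, for $u\in U\otimes\Q$, the realization of $u\circ\pi$ at $\ell\neq p$ lies in the coset $\mu$ of $U(-1)\otimes\Z_\ell$ exactly when $u\in\mu+U\otimes\Z_\ell$. Also $Q(u\circ\pi)=pQ(u)$. At $p$, the lattice $U\pi\oplus P$ is contained in $L(x)$ and has the same discriminant. It follows that $L(x)=U\pi\oplus P$, with the same labeling of cosets as for $L$, and that
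\[
 (g\otimes g')\cdot\theta_x=k\sum_\mu g_\mu(\tau)\theta_\mu(p\tau).
\]

A vector $v\in\wt L(x)$ outside $P^\vee$ has norm at least $p\min_{0\neq u\in U^\vee}Q(u)$, so $c(v)=0$ when $p$ is large. Applying \eqref{eq:family} over the local ring of $F$ at $\mfp$, with $\cV=P^\vee$, gives $\psi^*(x)=\alpha\bmod\mfp$. Finally $\alpha^{p+1}\equiv\alpha\bar\alpha\pmod\mfp$, so part (b) is Theorem \ref{thm:main}(b).
\end{proof}

\end{document}
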